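\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\Ls}{\mathscr L}
\newcommand{\Ps}{\mathscr P}
\newcommand{\Hs}{\mathscr H}
\newcommand{\As}{\mathscr A}
\newcommand{\w}{\mathsf w}
\newcommand{\e}{\mathsf e}
\newcommand{\ve}{\varepsilon}

\title[Boundary Schauder estimates]{Boundary Schauder estimates for H\"ormander operators: a necessary and sufficient condition}
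\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Banerjee, Garofalo and Munive proved $\Gamma^{k,\alpha}$ Schauder estimates, $k\ge2$, near a non-characteristic boundary of Euclidean class $C^{k,\alpha}$ in a Carnot group. We consider non-divergence operators built on an arbitrary system of smooth H\"ormander vector fields, with drift, and determine all bounded open sets on which the Dirichlet problem is solvable in $\Gamma^{k,\alpha}$. Given the maximum principle, it is necessary and sufficient that each boundary point have a defining function $\rho$ of the intrinsic class $\Gamma^{k,\alpha}$ for which either the point is non-characteristic, or $\rho$ is a strict supersolution and $k+\alpha$ is less than the Liouville exponent of a quadric tangent cone. No regularity of the boundary, and no structure of the characteristic set, is assumed in advance.
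\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

For an elliptic operator, Schauder theory says that the solution of the Dirichlet problem in a smooth domain has two more H\"older derivatives than the right-hand side, up to the boundary. For the hypoelliptic operators of H\"ormander \cite{H} the interior form of this statement holds in the non-isotropic classes of Folland and Stein, see for instance \cite{RS,CH,BZ}. At the boundary its validity depends on the domain, even if the domain is real analytic. The purpose of this paper is to decide for which domains it holds.

The question goes back to Jerison. Smoothness up to a smooth non-characteristic boundary was known from \cite{KN,De}. In \cite{Je1} Jerison obtained sharp Schauder estimates there for the sub-Laplacian of the Heisenberg group $\mathbb H^n$. In \cite{Je2} he showed that they can fail at a characteristic point. He also proved positive results at what he called strongly isolated characteristic points of domains in $\mathbb H^n$. Such a point behaves like the vertex of a cone in the elliptic theory of Kondrat'ev \cite{Ko}, and the regularity is governed by the homogeneous solutions in a model paraboloid.

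Later work has mostly concerned the non-characteristic boundary. For Carnot groups, $\Gamma^{2,\alpha}$ estimates were proved in \cite{BCC} under a rank condition on the boundary and in \cite{CGS} for groups of Heisenberg type, and $\Gamma^{1,\alpha}$ estimates were proved in \cite{BGM1}. Banerjee, Garofalo and Munive \cite{BGM2} then obtained $\Gamma^{k,\alpha}$ estimates for all $k\ge2$, for operators $\sum a_{ij}X_iX_j$ on any Carnot group, near a non-characteristic boundary of Euclidean class $C^{k,\alpha}$. Their theorem is the starting point of this paper. For general H\"ormander systems, Street \cite{St1,St2,St3} has established trace theorems, subelliptic estimates and Gaussian bounds for a wide class of boundary problems with smooth coefficients, again near a smooth non-characteristic boundary. At characteristic points, Abedin and Tralli \cite{AT} proved a pointwise second order expansion in the half-space $\{t>0\}$ of $\mathbb H^n$, for a weighted class of right-hand sides.

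To state the results, let $X_0,X_1,\dots,X_m$ be smooth real vector fields on an open set $U\subset\R^{N_0}$ which, with their commutators, span $\R^{N_0}$ at every point. We allow $X_0=0$. The weights of the fields are $\w_0=2$ and $\w_1=\dots=\w_m=1$. For a word $I=(i_1,\dots,i_l)$ we put $X^I=X_{i_1}\cdots X_{i_l}$ and $|I|=\sum \w_{i_j}$, and we write $\nabla_X=(X_1,\dots,X_m)$. Derivatives are taken along the flows. An \emph{$X_i$-arc of size $s$} is an integral curve of $\pm X_i$ of duration $s^{\w_i}$.

For an open set $V$, let $\Gamma^2(V)$ be the set of $F$ such that $X^IF$ is continuous for $|I|\le2$. For non-integral $\sigma>0$, we say that $F\in\Gamma^\sigma(V)$, with norm at most $M$, if the derivatives $X^IF$, $|I|<\sigma$, are continuous and bounded by $M$, and
\begin{equation}\label{holder}
\operatorname{osc}X^IF\le Ms^{\sigma-|I|}\quad\text{on each $X_i$-arc of size $s$ in $V$, whenever } 0<\sigma-|I|<\w_i .
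\end{equation}
Locally, $\Gamma^{k+\alpha}$ is the Folland--Stein class $\Gamma^{k,\alpha}$ when $X_0=0$, and for the heat operator it is the parabolic H\"older class. We denote by $\Gamma^\sigma(\overline\Om)$ the restrictions to $\overline\Om$ of functions of class $\Gamma^\sigma$ in a neighbourhood of $\overline\Om$. Throughout the paper
\[
k\ge2,\qquad 0<\alpha<1,\qquad \gamma=k+\alpha,\qquad \beta=\gamma-2,
\]
and
\begin{equation}\label{L}
\Ls=\sum_{i,j=1}^m a_{ij}X_iX_j+X_0+\sum_{i=1}^m b_iX_i+b_0 .
\end{equation}
The coefficients are in $\Gamma^\beta(U)$, and $A=[a_{ij}]$ is symmetric with $\nu\mathbb I\le A\le\nu^{-1}\mathbb I$.

Let $\Om\subset U$ be any open set and $p\in\pa\Om\cap U$. A \emph{defining function} at $p$ is a function $\rho\in\Gamma^\gamma(V)$, with $V$ a neighbourhood of $p$, such that
\[
\rho>0\ \text{ in }\Om\cap V,\qquad \rho=0\ \text{ on }\pa\Om\cap V .
\]
Thus $\Om\cap V$ is a union of components of $\{\rho>0\}$.

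When $\nabla_X\rho(p)=0$ we attach an exponent to $p$ and $\rho$. Let $\F$ be the simply connected graded group whose Lie algebra has the basis $Y_1,\dots,Y_m$ in degree one, and the central elements $Y_0$ and $[Y_i,Y_j]$, $1\le i<j\le m$, in degree two. Let $\|\cdot\|$ be a homogeneous gauge on $\F$. There is exactly one homogeneous polynomial $q$ of degree two on $\F$ with $Y^Iq=X^I\rho(p)$ for $|I|=2$. For a constant matrix $A$ let $L_A=\sum a_{ij}Y_iY_j+Y_0$. We define $\lambda(p)$ as the infimum of the $\mu\ge0$ for which there is $v\in C(\F)$, $v\not\equiv0$, with
\begin{equation}\label{lambda}
L_{A(p)}v=0\ \text{ in }\{q>0\},\qquad v=0\ \text{ in }\{q\le0\},\qquad |v(z)|\le C(1+\|z\|)^\mu .
\end{equation}
If there is no such $\mu$, for instance if $q\le0$, then $\lambda(p)=\infty$. When $L_{A(p)}q<0$ and the cone $\{q>0\}$ carries a positive homogeneous solution, $\lambda(p)$ is its degree, see Lemma \ref{liou}(d).

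\begin{definition}\label{adm}
The point $p\in\pa\Om$ is \emph{$\gamma$-admissible} if there is a defining function $\rho\in\Gamma^\gamma(V)$ at $p$ satisfying one of the following conditions:
\begin{itemize}
\item[(N)] $\nabla_X\rho(p)\ne0$;
\item[(C)] $\nabla_X\rho(p)=0$, \ $\Ls\rho(p)<0$ \ and \ $\gamma<\lambda(p)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $p\in\pa\Om$ be $\gamma$-admissible, with $\rho$ and $V$ as above. There are a neighbourhood $V'$ of $p$ and $C>0$ with the following property. Let $f\in\Gamma^\beta(V)$, $\phi\in\Gamma^\gamma(V)$, and let $u\in\Gamma^2(\Om\cap V)\cap C(\overline\Om\cap V)$ be a bounded solution of
\[
\Ls u=f\ \text{ in }\Om\cap V,\qquad u=\phi\ \text{ on }\pa\Om\cap V .
\]
Then $u$ coincides on $\overline\Om\cap V'$ with a function $\bar u\in\Gamma^\gamma(V')$, and
\begin{equation}\label{ap}
\|\bar u\|_{\Gamma^\gamma(V')}\le C\big(\|u\|_{L^\infty(\Om\cap V)}+\|f\|_{\Gamma^\beta(V)}+\|\phi\|_{\Gamma^\gamma(V)}\big).
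\end{equation}
In case {\rm(N)} the coefficients, $f$ and $\phi$ need only be given in $\Om\cap V$, with their norms taken there. The set $V'$ and the constant $C$ depend only on the vector fields, $p$, $V$, $\gamma$, $\nu$, the norms of $\rho$ and of the coefficients, and on a lower bound for $|\nabla_X\rho(p)|$ in case {\rm(N)}, or on $A(p)$ and $q$ in case {\rm(C)}.
\end{theorem}

The second result shows that the hypothesis on the boundary cannot be weakened.

\begin{theorem}\label{iff}
Let $\Om\Subset U$ be any open set, and assume that
\begin{equation}\label{MP}
\text{there is a smooth function $\psi$ with $\psi>0$ and $\Ls\psi<0$ on $\overline\Om$.}
\end{equation}
The following are equivalent.
\begin{itemize}
\item[(a)] For all $f\in\Gamma^{\beta}(\overline\Om)$ and $\phi\in\Gamma^\gamma(\overline\Om)$ there is $u\in\Gamma^\gamma(\overline\Om)$ with $\Ls u=f$ in $\Om$ and $u=\phi$ on $\pa\Om$.
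\item[(b)] Every point of $\pa\Om$ is $\gamma$-admissible.
\end{itemize}
\end{theorem}

Condition \eqref{MP} is the usual hypothesis for the maximum principle, and it makes $u$ unique. It holds whenever $b_0<0$ on $\overline\Om$, while admissibility does not depend on the $b_i$. For a Carnot group with $X_0=0$ and $b_0\le0$ it holds on every bounded set, with $\psi=K'-e^{Kx_1}$.

\begin{corollary}\label{step2}
Suppose that $X_0$, $X_i$ and $[X_i,X_j]$, $1\le i,j\le m$, span $\R^{N_0}$ at every point. Let $\Om=\{\rho>0\}\Subset U$ satisfy \eqref{MP}, where $\rho\in C^{k,\alpha}$ and $d\rho\neq0$ on $\pa\Om$. Then {\rm(a)} holds if and only if, for this $\rho$,
\[
\Ls\rho(p)<0\quad\text{and}\quad k+\alpha<\lambda(p)\qquad\text{at every $p\in\pa\Om$ with $\nabla_X\rho(p)=0$.}
\]
If $X_0=0$, then $\lambda(p)<\infty$ at each such point. Hence, for $X_0=0$ and smooth $\rho$ and coefficients, {\rm(a)} holds for all $k$ if and only if there are no characteristic points.
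\end{corollary}

\begin{remark}
Since $C^{k,\alpha}\subset\Gamma^{k+\alpha}$ locally, case (N) contains the theorem of \cite{BGM2}; the scale-invariant form stated there follows by translation, dilation and covering. Case (N) is stronger already in a Carnot group of step $r\ge2$. The set $\{x_1>\|x\|^\gamma\}$ satisfies (N) at the origin, but along a variable $t$ of the last layer its boundary behaves like $|t|^{\gamma/r}$, and for $r>\gamma$ it is not even $C^1$. Case (C) allows non-isolated characteristic points. It also covers the base of a parabolic cylinder and, for the Laplacian, plane sectors of opening less than $\pi/\gamma$ and the cusp $\{x_1>0,\ |x_2|<x_1^2\}$. Example \ref{ball} gives the exact range of $\gamma$ for Euclidean balls in $\mathbb H^2$.
\end{remark}

The proof of Theorem \ref{main} uses the lifting theorem of Rothschild and Stein \cite{RS} and Caffarelli's compactness method \cite{Ca}. Following De Silva and Savin \cite{DS} and \cite{BGM2}, we approximate $u$ by polynomials multiplied by a function that vanishes on the boundary. We use $\rho$ where these works use the Riemannian distance. The passage from Liouville theorems to estimates is in the manner of \cite{Si,RoS}, and the Liouville theorems are proved by taking differences as in \cite{RoS}. Our differences are along right-invariant fields, a device used in the interior in \cite{BB1}.

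The main new point is the treatment of scales. Seen from a point of $\Om$, the function $\rho$ looks like a quadric at large scales, like a linear function at intermediate scales, and like a constant at small scales. The transitions occupy a bounded number of steps of the iteration, wherever the point is. So no information on the characteristic set is needed.

For the converse, the defining function is the solution of $\Ls\rho=-1$. Polynomials in $\rho$ and $\nabla_X\rho$, used as right-hand sides, show that $P\mapsto L_{A(p)}(qP)$ is injective in degrees up to $k-2$. This map is the analogue of the Fischer operator used in \cite{KS}. One more right-hand side produces a supersolution in the cone that grows faster than $\|z\|^\gamma$, which also excludes the endpoint $\gamma=\lambda(p)$.

Sections \ref{S:prel} and \ref{S:back} contain the geometric tools and the analysis of the model problems. Theorem \ref{main} is proved in Section \ref{S:main}, and the remaining results in Section \ref{S:iff}.

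\section{Preliminaries on H\"ormander vector fields}\label{S:prel}

We use without comment that the classes $\Gamma^\sigma$ are algebras, decrease with $\sigma$, and that $X^I$ maps $\Gamma^\sigma$ to $\Gamma^{\sigma-|I|}$. For continuous $F,G$ and a smooth field $Z$, the identity $ZF=G$ holds along the flow of $Z$ if and only if it holds in distributions. So a $\Gamma^2$ function can be differentiated twice along $\sum_{i\ge1}\xi_iX_i$, $\xi\in\R^m$, and once along $[X_i,X_j]$, $i,j\ge1$, with the expected formulas.

Fix $p\in U$ and an integer $r\ge k$ such that the commutators of weight at most $r$ span $\R^{N_0}$ at $p$. Let $\g=\g_1\oplus\dots\oplus\g_r$ be the free Lie algebra on generators $Y_0,\dots,Y_m$ of weights $\w_i$, modulo the elements of weight greater than $r$. Choose a basis $Y_{[1]},\dots,Y_{[N]}$ of commutators, beginning with $Y_1,\dots,Y_m$, and identify the corresponding group $(\G,\circ)$ with $\g=\R^N$ by the exponential map. Elements of $\g$ are regarded as left-invariant fields. Note that $\F=\G/\exp(\g_3\oplus\dots\oplus\g_r)$.

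We write $z^{(j)}$ for the component of $z$ in $\g_j$, and
\[
\delta_tz=\sum_j t^jz^{(j)}\quad(t\ne0),\qquad \|z\|=\Big(\sum_j|z^{(j)}|^{2r!/j}\Big)^{1/2r!},\qquad B_R=\{\|z\|<R\}.
\]
Let $\Hs_l$ be the space of polynomials homogeneous of degree $l$ for $\delta_t$, let $\Ps_l=\bigoplus_{j\le l}\Hs_j$, and let $|P|$ be the largest modulus of a coefficient of $P$. Freeness has two consequences. Every linear change of $Y_1,\dots,Y_m$ extends to a graded automorphism fixing $Y_0$. Also, the words $Y^I$ of a given weight $l\le r$ are linearly independent, so by \cite[Chapter 1, \S C]{FS}
\begin{equation}\label{free}
\text{a unique $P\in\Hs_l$ has arbitrarily prescribed derivatives $Y^IP$, $|I|=l$.}
\end{equation}

The next statement is the lifting and approximation theorem with a drift of weight two, see \cite{RS} and \cite[Chapter 10]{BB2}.

\begin{theorem}\label{lift}
Near $(p,0)\in\R^{N_0}\times\R^{N-N_0}$ there are smooth fields $\widetilde X_i=X_i+\sum_lh_{il}(x,\xi)\pa_{\xi_l}$ with the following properties. For $x\in\R^N$ near $(p,0)$, the map $E_x(z)=\exp\big(\sum z_l\widetilde X_{[l]}\big)(x)$ is a diffeomorphism of a fixed neighbourhood of $0$ onto a neighbourhood of $x$, depending smoothly on $x$. With $E_{x,t}=E_x\circ\delta_t$,
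\begin{equation}\label{approx}
X_i^{x,t}:=t^{\w_i}E_{x,t}^*\widetilde X_i=Y_i+O(t)\qquad\text{as }t\to0,
\end{equation}
in $C^l(B_R)$ for all $l$ and $R$, uniformly in $x$.
\end{theorem}

A function on $\R^{N_0}$, viewed as independent of $\xi$, has the same derivatives for $\widetilde X$ as for $X$, and its H\"older norms do not increase. In particular, admissibility passes from $\Om$ to $\Om\times\R^{N-N_0}$, with the same $q$. In the other direction we use averaging.

\begin{lemma}\label{descent}
If $F\in\Gamma^\sigma$ is supported in a small compact neighbourhood of $(p,0)$, then $\mathcal MF(x)=\int F(x,\xi)\,d\xi$ is of class $\Gamma^\sigma$ for the $X_i$, with norm at most $C\|F\|_{\Gamma^\sigma}$.
\end{lemma}

\begin{proof}
The flow of $\widetilde X_i$ maps fibres to fibres. So, for small $\tau$,
\[
\mathcal MF(e^{\tau X_i}x)=\int F\big(e^{\tau\widetilde X_i}(x,\xi)\big)J_i(\tau,x,\xi)\,d\xi,
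\]
with a smooth Jacobian $J_i=1+O(\tau)$. Differentiating repeatedly, we get $X^I\mathcal MF=\mathcal MF_I$ with $F_I\in\Gamma^{\sigma-|I|}$. The same formula for $F_I$ gives \eqref{holder}.
\end{proof}

From now on, unless we say otherwise, we work with the lifted objects, drop the tildes and write $p$ for $(p,0)$. Points are near $p$ and scales are small. Put $\Theta_x=E_x^{-1}$, $\Om^{x,t}=E_{x,t}^{-1}(\Om)$, and define $\Ls^{x,t}$ by
\[
\Ls^{x,t}(F\circ E_{x,t})=t^2(\Ls F)\circ E_{x,t}.
\]
Let $d(x,y)$ be the infimum of the sum of the sizes over all chains of arcs from $x$ to $y$, and let $B(x,t)$ be the corresponding balls, which are connected. The following facts are well known, see \cite{NSW}; we include the short proof.

\begin{lemma}\label{dist}
{\rm(a)} We have $d(x,y)\approx\|\Theta_x(y)\|$, and $x$ is joined to $y$ by at most $C$ arcs of size at most $Cd(x,y)$.

{\rm(b)} For $z,z'\in B_R$ and $t\le t(R)$, we have $c_Rt|z-z'|\le d(E_{x,t}z,E_{x,t}z')\le C_Rt|z-z'|^{1/r}$.
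\end{lemma}

\begin{proof}
By the proof of Chow's theorem, some map $\tau\mapsto e^{\tau_JY_{i_J}}\cdots e^{\tau_1Y_{i_1}}(0)$ is a submersion at a point where its value is $0$. By \eqref{approx}, for small $t$ the same map for the $X_i^{x,t}$ sends a fixed bounded set onto a set containing a fixed ball $B_c$. Taking $t=2\|\Theta_x(y)\|/c$, we get a chain of $J$ arcs of size $O(\|\Theta_x(y)\|)$. Conversely, a chain of total size $s$ has duration at most $1/K$ in the chart $E_{x,Ks}$, so it stays in $B_1$ if $K$ is large. This proves (a).

If $y=E_{x,t}z$, then $E_{x,t}^{-1}E_{y,t}(\zeta)=z\circ\zeta+O(t)$ in $C^1_{loc}$ by \eqref{approx}. So $\zeta=E_{y,t}^{-1}E_{x,t}z'$ satisfies $|\zeta|\approx|z-z'|$, and (b) follows from (a).
\end{proof}

\section{Further background material}\label{S:back}

At a local maximum of $F\in\Gamma^2$ we have
\begin{equation}\label{max}
X_0F=\dots=X_mF=0,\qquad \sum a_{ij}X_iX_jF\le0,
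\end{equation}
as one sees by restricting $F$ to integral curves. So $\Gamma^2$ solutions are viscosity solutions. By \cite{I}, a continuous viscosity solution of a linear degenerate elliptic equation with smooth coefficients is a distributional solution. The stability of viscosity solutions \cite{CIL} and the hypoellipticity of $L_A$ \cite{H} now give the following lemma. Here and below, in a sequence of operators $\Ls_n$ the constant $\nu$ and the bounds on the coefficients are fixed.

\begin{lemma}\label{stab}
Let $t_n\to0$ and $A_n(x_n)\to A$. Suppose that $w_n\in\Gamma^2$, and that $w_n\to v$ and $\Ls_n^{x_n,t_n}w_n\to G$ locally uniformly in an open subset of $\G$, with $G$ smooth. Then $v$ is smooth and $L_Av=G$ there.
\end{lemma}

We also need a barrier.

\begin{lemma}\label{barrier}
Let $\mathscr M=\sum a_{ij}Z_iZ_j+Z_0+\sum b_iZ_i$ in $B_1$, with bounded coefficients, $A\ge0$, and smooth fields $Z_i$ bounded in $C^1$. Let $\varrho\in\Gamma^2(B_1)$ be bounded, with $\mathscr M\varrho-\langle A\nabla_Z\varrho,\nabla_Z\varrho\rangle\le-c<0$. Let $w\in C(B_1)$ satisfy $w\le1$ and vanish on $\{\varrho\le0\}$, and assume that $w\in\Gamma^2$ and $\mathscr Mw\ge-1$ in $\{\varrho>0\}$. Then $w\le C_R\varrho_+$ in $B_R$ for each $R<1$, where $C_R$ depends only on $R$, $c$ and the stated bounds.
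\end{lemma}

\begin{proof}
Let $z_0\in B_R\cap\{\varrho>0\}$ and $R<R'<1$. Consider $w-K_1|z-z_0|^2-K_2(1-e^{-\varrho})$ in $O=B_{R'}\cap\{\varrho>0\}$. For $K_1$ large it is nonpositive on $\pa O$. For $K_2$ larger still it is a strict subsolution, so by \eqref{max} it has no interior maximum. Now evaluate it at $z_0$.
\end{proof}

\subsection{Taylor polynomials and Whitney extension}
In this subsection $0<\sigma\le\gamma$ is not an integer, $l=\lfloor\sigma\rfloor$, and $\|F\|_\sigma$ is the $\Gamma^\sigma$ norm in a fixed neighbourhood of $p$.

If $P\in\Hs_j$, then by \eqref{approx}
\[
X^I(P\circ\Theta_x)(x)=t^{j-|I|}\big(Y^IP(0)+O(t)\big).
\]
So this derivative is $0$ for $|I|<j$ and is $Y^IP$ for $|I|=j$. By \eqref{free} and triangularity, for $F\in\Gamma^\sigma$ there is a unique $T_xF\in\Ps_l$ such that $X^I(F-T_xF\circ\Theta_x)(x)=0$ for $|I|\le l$. We have $|T_xF|\le C\|F\|_\sigma$, and the part $T_x^jF$ of degree at most $j$ depends only on the $X^IF(x)$ with $|I|\le j$.

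\begin{lemma}\label{taylor}
Let $\|F\|_\sigma\le1$ and $|I|\le l$. Then
\begin{equation}\label{tay}
|X^I(F-T_xF\circ\Theta_x)(y)|\le Cd(x,y)^{\sigma-|I|}.
\end{equation}
If in addition $|F|\le t^\sigma$ on $B(x,t)$, then
\begin{equation}\label{markov}
|X^IF(y)|\le C\big(t+d(x,y)\big)^{\sigma-|I|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G=F-T_xF\circ\Theta_x$, so that $\|G\|_\sigma\le C$. We propagate the bounds $|X^IG|\le Cd(x,y)^{\sigma-|I|}$, which hold at $x$, along the boundedly many arcs of Lemma \ref{dist}(a). On an $X_i$-arc we use downward induction on $|I|$. If $|I|+\w_i>l$ we apply \eqref{holder}, and otherwise we integrate $X_iX^IG$. This gives \eqref{tay}.

Under the additional hypothesis, $T_xF\circ\delta_t=O(t^\sigma)$ on a fixed ball. So $|T_xF\circ\delta_s|\le Cs^\sigma$ for $s\ge t$. Now use \eqref{approx} at the scale $s=t+d(x,y)$, together with \eqref{tay}.
\end{proof}

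In particular $X^IF$ is H\"older continuous for $d$ with exponent $\min\{1,\sigma-|I|\}$. The next lemma is Whitney's construction \cite{W}.

\begin{lemma}\label{whitney}
Let $E$ be a nonempty subset of a small neighbourhood of $p$. For $x\in E$ let $F_x=Q_x\circ\Theta_x$, with $Q_x\in\Ps_l$ and $|Q_x|\le1$. Suppose that for distinct $x,y\in E$, with $t=d(x,y)$, we have $|F_x-F_y|\le t^\sigma$ on some ball of radius $ct$ contained in $B(x,t)$. Then there is $F$ with $\|F\|_\sigma\le C$ and $F(x)=F_x(x)$ on $E$.
\end{lemma}

\begin{proof}
By \eqref{markov},
\begin{equation}\label{W}
|X^I(F_x-F_{x'})(y)|\le C\big(d(x,y)+d(x',y)\big)^{\sigma-|I|},\qquad x,x'\in E,
\end{equation}
for $|I|\le l$. For $l<|I|\le l+2$ this is trivial, as the $F_x$ are uniformly smooth. Passing to limits of the $Q_x$, we may assume that $E$ is closed.

By Lemma \ref{dist}(a), Lebesgue measure is doubling for $d$. So the complement of $E$ has a Whitney covering by balls of radii $s_j$, comparable to their distances from $E$, whose doubles have bounded overlap. By \eqref{approx} there is a subordinate partition of unity with $|X^I\chi_j|\le Cs_j^{-|I|}$. Choose $x_j\in E$ within $Cs_j$ of the $j$-th ball, and set $F=\sum\chi_jF_{x_j}$ off $E$. Put $F_I=X^IF$ off $E$ and $F_I(x)=X^IF_x(x)$ on $E$. From \eqref{W} and the Leibniz rule,
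\begin{align*}
|F_I(y)-X^IF_x(y)|&\le Cd(x,y)^{\sigma-|I|} &&(x\in E,\ |I|\le l),\\
|X^IF(y)|&\le Cd(y,E)^{\sigma-|I|} &&(y\notin E,\ l<|I|\le l+2).
\end{align*}
The first bound shows that $F_I$ is continuous, and that $X_iF_I=F_{(i,I)}$ on $E$ too if $|I|+\w_i\le l$. It also gives \eqref{holder} on arcs of size $s$ that come within $s$ of $E$. On the other arcs, integrate the second bound.
\end{proof}

\begin{lemma}\label{ext}
In case {\rm(N)}, each $F\in\Gamma^\sigma(\Om\cap V)$ has a $\Gamma^\sigma$ extension to a neighbourhood of $p$, with norm at most $C\|F\|_{\Gamma^\sigma(\Om\cap V)}$.
\end{lemma}

\begin{proof}
Let $Z$ be one of $\pm X_1,\dots,\pm X_m$ with $Z\rho\ge c$ near $p$. Given $x,y\in\Om$, let $t=Kd(x,y)$, $x'=e^{tZ}x$ and $y'=e^{tZ}y$. These two arcs lie in $\Om$, and $\rho(x')\ge ct$. In the chart $E_{x,t}$ the points $x,y$ are at Euclidean distance $O(1/K)$. By Gronwall's lemma so are $x',y'$, and hence $d(x',y')\le CtK^{-1/r}$. Since $\rho$ is Lipschitz for $d$, the chain of Lemma \ref{dist}(a) from $x'$ to $y'$ lies in $\{\rho>0\}$, hence in $\Om$, if $K$ is a large constant.

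So the proof of \eqref{tay} applies to $x,y\in\Om$. Also $B(e^{sZ/2}x,c's)\subset\Om\cap B(x,s)$ for small $s$. Therefore Lemma \ref{whitney} applies to $F_x=T_xF\circ\Theta_x$.
\end{proof}

\subsection{The model problems}
Let $A$ be a constant matrix with $\nu\mathbb I\le A\le\nu^{-1}\mathbb I$. A \emph{model of type $\kappa$} is a polynomial $\pi\in\Hs_\kappa$ of the following form:
\[
\kappa=0:\ \pi=1;\qquad \kappa=1:\ \pi=\langle\xi,z^{(1)}\rangle,\ |\xi|=1;\qquad \kappa=2:\ \pi=q,\ L_Aq<0 .
\]
Let $D=\{\pi>0\}$. A \emph{null solution} in an open set $O$ is a function $v\in C(O)$ with $L_Av=0$ in $O\cap D$ and $v=0$ in $O\setminus D$. It is \emph{entire of growth $\mu$} if $O=\G$ and $|v|\le C(1+\|z\|)^\mu$. For $\kappa=2$ we write $\lambda$ for the exponent defined by \eqref{lambda}, and
\[
q=q_0(z^{(1)})+\Lambda(z^{(2)}),
\]
with $q_0$ a quadratic form and $\Lambda$ a linear form.

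After a graded automorphism we may take $A=\mathbb I$ and, if $\kappa=1$, take $\pi$ to be a multiple of $z_m$. The automorphisms needed form a compact set. So for $\kappa\le1$ the constants below depend on $A$ and $\pi$ only through $\nu$.

Hypoellipticity, the closed graph theorem and scaling give
\begin{equation}\label{int}
|Y^Iv(z)|\le C_IR^{-|I|}\sup_{z\circ B_R}|v|\qquad\text{if }L_Av=0\text{ in }z\circ B_R .
\end{equation}
For $\kappa=1,2$ and a suitable constant $K$, null solutions in $B_{2R}$, respectively $B_{KR}$, satisfy
\begin{align}
v(z)&\le CR^{-\kappa}\pi_+(z)\sup_{B_{2R}}v_+, \label{bar}\\
|v(z\circ\zeta)-v(z)|&\le CR^{-1}\|\zeta\|\sup_{B_{KR}}|v|, \label{lip}
\end{align}
for $z,\zeta\in B_R$. The first bound is Lemma \ref{barrier}. For the second, take $R=1$, $|v|\le1$ and $B_1\circ B_1\subset B_{K/2}$. Let $s\in[0,1)$ be maximal with $z\circ B_s\subset D$. By \eqref{bar}, $|v(z\circ\zeta)|\le C(s+\|\zeta\|)$ for $\zeta\in B_1$. This settles the case $\|\zeta\|\ge cs$, and \eqref{int} in $z\circ B_s$ settles the other.

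\begin{lemma}\label{liou}
Let $\kappa\in\{1,2\}$, and let $v$ be an entire null solution of growth $\mu$.
\begin{itemize}
\item[(a)] Let $H$ be a subgroup of $\G$ whose left translations preserve $\pi$, and put $\Delta_hv(z)=v(h\circ z)-v(z)$. Then $\Delta_{h_1}\cdots\Delta_{h_M}v=0$ for $M>r\mu$ and all $h_j\in H$.
\item[(b)] If $\kappa=1$, then $v=\pi_+P$ with $P$ a polynomial of degree at most $\mu-1$.
\item[(c)] If $\kappa=2$, the value of $\lambda$ is unchanged when $\F$ is replaced in \eqref{lambda} by $\G/H$, where $H$ is any closed, dilation invariant normal subgroup preserving $q$. In particular $v=0$ if $\mu<\lambda$.
\item[(d)] If $\kappa=2$, $D\neq\varnothing$, and $v_0$ is an entire null solution which is positive in $D$ and homogeneous of degree $\lambda_0$, then $\lambda=\lambda_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $\g_j$ component of $z^{-1}\circ h\circ z=e^{-\operatorname{ad}z}h$ has degree at most $j-1$ in $z$. So $\|z^{-1}\circ h\circ z\|\le C_h(1+\|z\|)^{1-1/r}$. If $\mu\ge1$, then by \eqref{lip} $\Delta_hv$ is a null solution of growth $\mu-1/r$. If $\mu<1$, then $v=0$ by \eqref{bar}.

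(b) Take $A=\mathbb I$, $\pi=z_m$ and $H=\{z_m=0\}$. Use the polynomial coordinates $(h,s)\in H\times\R$ given by $z=h\circ\exp(sY_m)$. Then $Y_m=\pa_s$. For $i\ne m$, the field $Y_i$ acts in $h$ as the left-invariant field $e^{s\operatorname{ad}Y_m}Y_i$ of $H$. Hence
\begin{equation}\label{split}
L_A=\pa_s^2+\mathscr N,
\end{equation}
where $\mathscr N$ acts in $h$, has coefficients polynomial in $(h,s)$, and strictly lowers the weighted degree in $h$.

For $s>0$ the function $v(\cdot,s)$ is smooth. By (a), it is a polynomial of degree less than a fixed $M$ on each line through the origin. So it equals its Taylor polynomial, and $v=\sum_Jc_J(s)h^J$ is a finite sum. By \eqref{split}, $c_J''$ is a combination, with polynomial coefficients, of the $c_{J'}$ with $h^{J'}$ of higher weighted degree. By downward induction all the $c_J$ are polynomials. They vanish at $s=0$, and the growth bounds the degree.

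(c) Solutions on $\G/H$ pull back to $\G$ with the same growth. Conversely, if $v\ne0$, then by (a) some iterated difference of $v$, possibly $v$ itself, is nonzero and $H$-invariant. It descends to $\G/H$ with growth $\mu$. So each such quotient, $\F$ included, has the same exponent as $\G$.

(d) Clearly $\lambda\le\lambda_0$. Let $\ve=2^{-\lambda_0-1}$. By compactness $Cq_+\le\ve+Kv_0$ in $B_1$ for some $K$, with $C$ as in \eqref{bar}. So if $M\geq 0$ and a null solution is at most $M$ in $B_{2R}$, it is at most $\ve M+KMR^{-\lambda_0}v_0$ in $B_R$. Subtracting this multiple of $v_0$ and repeating, we get
\[
v\le\big(\ve^{j+1}+2KR^{-\lambda_0}v_0\big)\sup_{B_{2R}}|v|\qquad\text{in }B_{2^{-j}R}.
\]
Take $R=2^jR_0$ and let $j\to\infty$. If $\mu<\lambda_0$ we obtain $v\le0$, and likewise $-v\le0$.
\end{proof}

\begin{lemma}\label{model}
Let $\gamma<\gamma'<k+1$, with $\gamma'<\lambda$ if $\kappa=2$. Let $v\in C(B_1)$ satisfy $|v|\le1$, $v=0$ off $D$, and $L_Av=G$ in $D\cap B_1$, where $G\in\Ps_{k-2}$, and $G=0$ if $\kappa=2$. Then for each $\theta\in(0,1)$ there is $P\in\Ps_{k-\kappa}$, with $P=0$ if $\kappa=2$, such that
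\[
|v-\pi_+P|\le C\theta^{\gamma'}\quad\text{in }B_\theta .
\]
\end{lemma}

\begin{proof}
Suppose first that $\kappa\le1$. Integrating the equation against test functions gives $|G|\le C$. Let $\mathcal I$ denote double integration in $s$ from $0$, in the coordinates of \eqref{split}. The finite sum $Q=\sum_{j\ge0}(-\mathcal I\mathscr N)^j\mathcal IG$ lies in $s\Ps_{k-1}$ and solves $L_AQ=G$. Subtracting it in $D$, we may assume $G=0$. The case $\kappa=0$ now follows from \eqref{int}.

Let $\kappa\ge1$. Let $\mathscr V$ be the space of entire null solutions of the form $\pi_+P$, $P\in\Ps_{k-1}$, if $\kappa=1$, and let $\mathscr V=\{0\}$ if $\kappa=2$. By Lemma \ref{liou}, $\mathscr V$ contains every entire null solution of growth $\gamma'$. Put $\mathcal E(v,\theta)=\min_{h\in\mathscr V}\sup_{B_\theta}|v-h|$.

Suppose that $\theta^{-\gamma'}\mathcal E(v,\theta)$ is not uniformly bounded. Almost maximizing it over intervals $[\theta_0,1]$, we find $v_n$ and $\theta_n\to0$ such that $\mathcal E_n=\mathcal E(v_n,\theta_n)>0$ and $\mathcal E(v_n,R\theta_n)\le2R^{\gamma'}\mathcal E_n$ for $1\le R\le1/\theta_n$. Let $h_n$ attain $\mathcal E_n$, and set $w_n=(v_n-h_n)\circ\delta_{\theta_n}/\mathcal E_n$. Then $\mathcal E(w_n,1)=\sup_{B_1}|w_n|=1$.

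The best approximations of $w_n$ on $B_{2^j}$ and $B_{2^{j+1}}$ differ by $O(2^{j\gamma'})$ on $B_{2^j}$, hence by $O(2^{j(\gamma'-k)}R^k)$ on $B_R$ for $R\ge2^j$. Summing, $|w_n|\le CR^{\gamma'}$ on $B_R$ for $1\le R\le1/(2\theta_n)$. By \eqref{lip} a subsequence converges to an entire null solution $w$ of growth $\gamma'$ with $\mathcal E(w,1)=1$. This contradicts $w\in\mathscr V$.
\end{proof}

For a model of type $2$ we set
\[
SP=L_A(qP),\qquad \As=\R[q,Y_1q,\dots,Y_mq].
\]
The operator $S$ preserves each $\Hs_j$, and it preserves the graded algebra $\As$ because $Y_iY_jq$ and $Y_0q$ are constants.

\begin{lemma}\label{fischer}
{\rm(a)} Suppose that $S$ is injective on $\Hs_i$ for all $i<j$. If $P\in\Hs_j$ and $SP\in\As$, then $P\in\As$.

{\rm(b)} If $\lambda>k$, then $S$ is invertible on $\Ps_{k-2}$.
\end{lemma}

\begin{proof}
(a) For homogeneous $Y\in\g$, the right-invariant field $\check Y$ lowers degrees and commutes with the $Y_i$. If $\check Yq=0$, then $\check Y$ annihilates $\As$ and commutes with $S$. So $S\check YP=0$, and $\check YP=0$.

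Apply this to $Y\in\g_i$, $i\ge3$, and to $Y\in\ker\Lambda\subset\g_2$. We find $P=\Phi(z^{(1)},q)$ for a polynomial $\Phi$, which we take independent of its last variable if $\Lambda=0$. Next let $Y\in\g_1$ lie in the kernel of all the linear forms $Y_1q,\dots,Y_mq$. Then $Y_i\check Yq=\check YY_iq=0$, so the linear form $\check Yq$ vanishes. Hence $\check YP=0$, that is, $\pa_Y\Phi=0$. Thus $\Phi$ depends on $z^{(1)}$ only through the $Y_iq$.

(b) If $D\ne\varnothing$ and $SP=0$, then $q_+P$ is a null solution of growth $k$, so $P=0$. If $D=\varnothing$, then $q=q_0\le0$. By (a), a nonzero homogeneous element $P$ of $\ker S$ of least degree would depend only on $y=z^{(1)}$. With $A=\mathbb I$, the homogeneous harmonic polynomial $q_0P$ on $\R^m$ is orthogonal, for the Gaussian measure, to all polynomials of lower degree. So $\int q_0P^2e^{-|y|^2}dy=0$, which forces $P=0$. This last argument is that of Brelot and Choquet \cite{BC}.
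\end{proof}

\section{Proof of Theorem \ref{main}}\label{S:main}

The compactness argument needs interior equicontinuity, which the following estimate supplies.

\begin{proposition}\label{hol}
If $w$ is of class $\Gamma^2$ near $\overline{B(x,t)}$, then for $y\in B(x,t)$
\[
|w(y)-w(x)|\le C\Big(\frac{d(x,y)}t\Big)^{1/2}\sup_{B(x,t)}\big(|w|+t^2|\Ls w|\big).
\]
\end{proposition}

\begin{proof}
Let $\ell(y)=t-d(x,y)$, and let $[w]$ be the supremum of $(\ell(y)/d(y,y'))^{1/2}|w(y)-w(y')|$ over $0<d(y,y')\le\ell(y)/2$. It is finite, since $w$ is Lipschitz for $d$. It suffices to bound $[w]$ by $C\sup(|w|+t^2|\Ls w|)$.

If this fails, there are balls, operators and functions with $[w_n]=1$ for which the last supremum tends to $0$. Choose $y_n,y_n'$ where the quotient exceeds $1/2$, and put $s_n=d(y_n,y_n')$, $\ell_n=\ell(y_n)$. Then $s_n/\ell_n\to0$. Let
\[
v_n=(\ell_n/s_n)^{1/2}\big(w_n\circ E_{y_n,s_n}-w_n(y_n)\big).
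\]
By Lemma \ref{dist}, on each compact set and for large $n$ the $v_n$ are equicontinuous and $|v_n(z)|\le C\|z\|^{1/2}$. Also $|v_n|\ge1/2$ somewhere in a fixed ball, and $\Ls_n^{y_n,s_n}v_n\to0$. By Lemma \ref{stab} a subsequence converges to a nonconstant solution of some equation $L_Av=0$ on $\G$, with $|v|\le C\|z\|^{1/2}$. This contradicts \eqref{int}.
\end{proof}

We now turn to the theorem. Together with (N) and (C) we treat the interior case
\begin{itemize}
\item[(I)] $p\in V\subset\Om$ and $\rho\equiv1$,
\end{itemize}
which is needed in Section \ref{S:iff}. After lifting, and by Lemma \ref{ext}, all the data are defined in a full neighbourhood of $p$. Subtracting $\phi$ and normalizing, we assume $\phi=0$, $|u|\le1$ and $\|f\|_\beta\le1$. Constants have the dependence stated in the theorem.

For $x\in\Om$ put $\mu_0=\rho(x)$, $\mu_1=|\nabla_X\rho(x)|$, $\mu_2=1$, and
\[
\omega(t)=\mu_0+\mu_1t+\mu_2t^2,\qquad \rho_{x,t}=\frac{\rho\circ E_{x,t}}{\omega(t)},\qquad \pi_{x,t}=\frac{T_x^2\rho\circ\delta_t}{\omega(t)}.
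\]
Then $|\pi_{x,t}|\le C$. We also use the function
\begin{equation}\label{e}
\e=\big(\rho^2+|\nabla_X\rho|^4\big)^{1/4},\qquad\text{which satisfies}\quad \e(y)\le C\big(\e(x)+d(x,y)\big)
\end{equation}
by \eqref{tay}. For a function $h$ on $B_1$ and $\sigma\in\{\beta,\gamma\}$ let
\[
|h|_\sigma=|Q|+\sup_{0<\|z\|<1}\|z\|^{-\sigma}|h(z)-Q(z)|,
\]
where $Q\in\Ps_{\lfloor\sigma\rfloor}$, the \emph{polynomial part} of $h$, is the only polynomial that can make this finite. We have $|h_1h_2|_\sigma\le C|h_1|_\sigma|h_2|_\sigma$ and $|h|_\sigma\le C\|h\|_{C^{k+1}(B_1)}$.

\begin{lemma}\label{freeze}
For $|I|\le2$ and $P\in\Ps_k$,
\begin{gather}
|\rho_{x,t}-\pi_{x,t}|_\gamma+\big|(X^{x,t})^I\rho_{x,t}-Y^I\pi_{x,t}\big|_\beta\le Ct^\alpha,\label{fr1}\\
\big|\Ls^{x,t}(\rho_{x,t}P)-L_{A(x)}(\pi_{x,t}P)\big|_\beta\le Ct^\alpha|P|.\label{fr2}
\end{gather}
In case {\rm(C)}, let $S$ be formed with $A(p)$ and $q$. If $\e(x)\le t$, $P\in\Ps_{k-2}$ and $|P|\le1$, then
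\begin{equation}\label{fr3}
|\pi_{x,t}-q|+\big|\Ls^{x,t}(\rho_{x,t}P)-SP\big|_\beta\le C\big(t^\alpha+d(x,p)^\alpha+\e(x)/t\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho'=\rho-T_x^2\rho\circ\Theta_x$. The Taylor polynomial of $X^I\rho'\in\Gamma^{\gamma-|I|}$ at $x$ has no terms of degree at most $2-|I|$. By \eqref{tay}, $t^{|I|}(X^I\rho')\circ E_{x,t}$ is a polynomial with coefficients $O(t^3)$, plus $O(t^\gamma\|z\|^{\gamma-|I|})$. Divide by $\omega(t)\ge t^2$, and apply \eqref{approx} to $\pi_{x,t}$. This gives \eqref{fr1}.

By \eqref{tay} again, $|a_{ij}\circ E_{x,t}-a_{ij}(x)|_\beta\le Ct^\alpha$, and the lower order coefficients of $\Ls^{x,t}$ are $O(t)$ in this norm. So \eqref{fr2} follows from the Leibniz rule. In case (C) we have $T_p^2\rho=q$, and $T^2_x\rho$ and $A(x)$ are $\alpha$-H\"older in $x$. This gives \eqref{fr3}.
\end{proof}

Given $\eta\in(0,1/2)$, we say that the scale $t$ has \emph{type $\kappa$} at $x$ if $\mu_\kappa t^\kappa\ge(1-\eta)\omega(t)$. In cases (N) and (I) no small scale has type $2$. The proof has three steps:
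\begin{itemize}
\item[1.] an expansion of $u$ of order $\gamma$ at every point of $\Om$ near $p$, with uniform constants;
\item[2.] compatibility of the expansions at different points;
\item[3.] extension, and return to the original variables.
\end{itemize}

\medskip\noindent\textbf{Step 1.} We first gain one scale.

\begin{lemma}[Compactness lemma]\label{comp}
There are $\theta,\eta\in(0,1/2)$ and $C_0$ with the following property. Let $x\in\Om$, $d(x,p)\le\eta$, and let $t\le\eta$ have type $\kappa$ at $x$. Let $w\in C(B_1)$ vanish off $\Om^{x,t}$ and be of class $\Gamma^2$ in $\Om^{x,t}\cap B_1$, with
\[
|w|\le1,\qquad|\Ls^{x,t}w-G|\le\eta\qquad\text{in }\Om^{x,t}\cap B_1 .
\]
Here $G\in\Ps_{k-2}$, and $G=0$ if $\kappa=2$. Then there is $P\in\Ps_{k-\kappa}$, with $|P|\le C_0$ and with $P=0$ if $\kappa=2$, such that
\[
|w-\rho_{x,t}P|\le\theta^\gamma\qquad\text{in }\Om^{x,t}\cap B_\theta .
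\]
\end{lemma}

\begin{proof}
Fix $\theta$ so that $C\theta^{\gamma'}\le\theta^\gamma/2$ in Lemma \ref{model}, for all models of types $0$ and $1$ and, in case (C), for $A(p)$ and $q$. The polynomial given by that lemma satisfies $|\pi_+P|\le2$ in $B_\theta$, so $|P|\le C_0$.

Suppose the statement fails for $\eta_n\to0$, with a fixed $\kappa$ and data $x_n,t_n,w_n,G_n$. The operator and the domain may also depend on $n$, within the stated bounds. Write $\rho_n$ and $\Om_n$ for the rescaled defining functions and domains. By Lemma \ref{freeze} we may assume that $A_n(x_n)\to A$ and that $\rho_n$ converges uniformly on $B_1$, with its derivatives of weight at most two, to a model $\pi$ of type $\kappa$. If $\kappa=2$, then $A=A(p)$ and $\pi=q$.

Let $\kappa\le1$. We claim that each compact subset of $D\cap B_1$ lies in $\Om_n$ for large $n$. The set $D\cap B_1$ is connected, $\Om_n$ is a union of components of $\{\rho_n>0\}$, and $0\in\Om_n$. This settles $\kappa=0$. If $\kappa=1$, choose $i$ with $Y_i\pi\ne0$ and follow $\pm X_i^{x_n,t_n}$ from $0$ for time $1/2$, in the direction in which $\rho_n$ increases. The endpoints lie in $\Om_n$ and converge to a point of $D\cap B_1$, which proves the claim.

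It follows that $G_n$ is bounded. Otherwise Lemma \ref{stab}, applied to $w_n/|G_n|\to0$, would show that a nonzero polynomial vanishes on $D\cap B_1$. So in all cases we may assume $G_n\to G$.

The $w_n$ are equicontinuous at the points of $D\cap B_1$, by Proposition \ref{hol} and Lemma \ref{dist}(b). If $\kappa\ge1$, then $L_A\pi-\langle A\nabla_Y\pi,\nabla_Y\pi\rangle\le-c$. So Lemma \ref{barrier}, with the zero order term moved to the right-hand side, gives $|w_n|\le C_R(\rho_n)_+$ in $B_R$, $R<1$. This yields equicontinuity at the remaining points of $B_1$.

Hence a subsequence converges locally uniformly to a function $v$, which by Lemma \ref{stab} satisfies the hypotheses of Lemma \ref{model}. With $P$ from that lemma, $|w_n-(\rho_n)_+P|\le\theta^\gamma$ in $B_\theta$ for large $n$. This is a contradiction.
\end{proof}

In case (C) we must first remove the Taylor polynomial of $f$. By Lemma \ref{fischer}(b), $S$ is invertible on $\Ps_{k-2}$. Fix a small $t_*$, and let $d(x,p)$ be much smaller than $t_*$; note that $\e(x)\le Cd(x,p)$. By \eqref{fr3}, the map sending $P\in\Ps_{k-2}$ to the polynomial part of $\Ls^{x,t_*}(\rho_{x,t_*}P)$ has a bounded inverse. So, by \eqref{tay}, there is $P_x\in\Ps_{k-2}$ with $|P_x|\le C$ such that $\Psi_x=\rho\cdot(P_x\circ\Theta_x)$ satisfies
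\begin{equation}\label{Psi}
|\Ls\Psi_x-f|\le Cd(x,\cdot)^\beta\qquad\text{in a full neighbourhood of }p .
\end{equation}
In cases (N) and (I) we put $\Psi_x=0$.

\begin{lemma}\label{expansion}
For $x\in\Om$ near $p$ there is $F_x=Q_x\circ\Theta_x$, with $Q_x\in\Ps_k$ and $|Q_x|\le C$, such that for $y$ near $p$
\begin{align}
|u(y)-F_x(y)|&\le Cd(x,y)^\gamma &&\text{if }y\in\Om,\label{ex1}\\
|F_x(y)-\Psi_x(y)|&\le C\big(d(x,y)+\e(x)\big)^\gamma &&\text{for all }y.\label{ex2}
\end{align}
\end{lemma}

\begin{proof}
Work in the chart $E_x$. Let $t_j=\theta^jt_0$, with a fixed small $t_0\le\eta$, and let $u_0=u-\Psi_x$. We construct functions $u_j$ vanishing on $\pa\Om$, polynomials $G_j\in\Ps_{k-2}$ and numbers $M_j$ such that
\begin{equation}\label{ind}
|u_j|\le M_jt_j^\gamma,\qquad |\Ls u_j-G_j|\le\eta M_j\|z\|^\beta\qquad\text{in }\Om\cap B_{t_j}.
\end{equation}
This holds for $j=0$ with $M_0=C$, and with $G_0=0$ in case (C). There are three possibilities for $t_j$.

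If $t_j$ has no type, keep $u_j,G_j$ and set $M_{j+1}=\theta^{-\gamma}M_j$.

If $t_j$ has type $2$, then so have all earlier scales, because $t^2/\omega(t)$ increases with $t$. Inductively $G_j=G_0=0$. Lemma \ref{comp}, applied to $w=u_j\circ\delta_{t_j}/(M_jt_j^\gamma)$ extended by zero, lets us keep $u_j,G_j,M_j$.

If $t_j$ has type $\kappa\le1$, the same application gives $P_j\in\Ps_{k-\kappa}$. We set
\[
\Pi_j=M_jt_j^\gamma\,(\rho_{x,t_j}P_j)\circ\delta_{1/t_j},\qquad u_{j+1}=u_j-\Pi_j,\qquad \ve_j=t_j^\alpha+\sum_{i>\kappa}\frac{\mu_it_j^i}{\mu_\kappa t_j^\kappa}.
\]
The terms of $\pi_{x,t_j}P_j$ of degree greater than $k$ have coefficients $O(\ve_j)$. By \eqref{fr1} and \eqref{fr2} there are $Q_j\in\Ps_k$ and $G_j'\in\Ps_{k-2}$ such that $|Q_j\circ\delta_{t_j}|\le CM_jt_j^\gamma$ and
\begin{equation}\label{corr}
|\Pi_j-Q_j|\le CM_j\ve_j\|z\|^\gamma,\qquad|\Ls\Pi_j-G_j'|\le CM_j\ve_j\|z\|^\beta\qquad\text{in }B_{t_j}.
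\end{equation}
So \eqref{ind} holds for $j+1$, with $G_{j+1}=G_j-G_j'$ and $M_{j+1}=(1+C\ve_j/\eta)M_j$. In the first two cases we put $\Pi_j=Q_j=\ve_j=0$.

We claim that $M_j\le C$, independently of $x$. At a scale with no type, the two largest of the numbers $\mu_0,\mu_1t_j,t_j^2$ have ratio between $\eta/2$ and $2/\eta$. For each of the three pairs this happens for at most $C(\eta,\theta)$ values of $j$. Next, for $i>\kappa$ the ratios $\mu_it_j^i/\mu_\kappa t_j^\kappa$ decrease geometrically in $j$ and are at most $1$ at scales of type $\kappa$. Hence $\sum\ve_j\le C$, and the claim follows.

Consequently $|Q_j(z)|\le Ct_j^\alpha(t_j+\|z\|)^k$, and $Q=\sum Q_j$ converges. In $\Om\cap\{t_{J+1}\le\|z\|<t_J\}$, by \eqref{ind} and \eqref{corr},
\[
|u_0-Q|\le|u_J|+\sum_{j<J}|\Pi_j-Q_j|+\sum_{j\ge J}|Q_j|\le Ct_J^\gamma .
\]
This gives \eqref{ex1} with $Q_x=T_x\Psi_x+Q$. Finally, $Q_j\ne0$ only if $t_j^2\le\mu_0+\mu_1t_j$, which implies $t_j\le2\e(x)$. So $|Q(z)|\le C(\e(x)+\|z\|)^\gamma$, and \eqref{ex2} follows.
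\end{proof}

\noindent\textbf{Step 2.} Let $x,y\in\Om$ be distinct and close to $p$, and let $t=d(x,y)$. We show that
\begin{equation}\label{compat}
|F_x-F_y|\le Ct^\gamma\quad\text{on a ball of radius $ct$ contained in }B(x,t).
\end{equation}
Let $\eta_1>0$ be a small constant, to be fixed in the second case.

\smallskip\noindent\textbf{Case (i):} $\e(x)\ge\eta_1t$. This is always so in cases (N) and (I). By \eqref{ex1} it suffices to find a ball of radius $ct$ in $\Om\cap B(x,t)$. On $B(x,t)$ the function $\rho$ has Lipschitz constant at most $C(\mu_1+t)$ for $d$. If $\mu_1\ge\eta_1t/2$, then $\rho$ increases at rate at least $c\mu_1$ along some $X_i$-arc, $i\ge1$, of size $c_1t$ starting at $x$. At its endpoint $\rho\ge cc_1\mu_1t$, and we centre the ball there. Otherwise $\rho(x)\ge ct^2$ and $\mu_1\le t$, and we centre it at $x$.

\smallskip\noindent\textbf{Case (ii):} $\e(x)<\eta_1t$. Now we are in case (C), and $\Om$ may be too thin to contain such a ball. We use the equation instead. Let $h=P_x\circ\Theta_x-P_y\circ\Theta_y$. By \eqref{Psi}, $|\Ls(\rho h)|\le Ct^\beta$ on $E_x(B_t)$. Since $h$ is uniformly smooth, $h\circ E_{x,t}=P+h'$ with $P\in\Ps_{k-2}$ and $\|h'\|_{C^2(B_1)}\le Ct^{k-1}\le Ct^\beta$. As $\omega(t)\ge t^2$, we obtain
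\[
\sup_{B_1}|\Ls^{x,t}(\rho_{x,t}P)|\le Ct^\beta .
\]
If $\eta_1$ is small, \eqref{fr3} and the invertibility of $S$ give $|P|\le Ct^\beta$. On $E_x(B_t)$ we have $|\rho|\le Ct^2$, and so $|\Psi_x-\Psi_y|=|\rho h|\le Ct^\gamma$. Since $\e(x)+\e(y)\le Ct$ by \eqref{e}, the estimate \eqref{compat} follows from \eqref{ex2}.

\medskip\noindent\textbf{Step 3.} By \eqref{ex1}, \eqref{compat} and Lemma \ref{whitney}, there is $F$ with $\|F\|_\gamma\le C$ which equals $u$ in the lifted domain near $(p,0)$. Choose a smooth $\chi$, supported close to $(p,0)$, with $\int\chi(x,\xi)\,d\xi=1$ for $x$ near $p$ in $\R^{N_0}$. Since $u$ does not depend on $\xi$, the function $\bar u=\mathcal M(\chi F)$ equals $u$ on $\overline\Om$ near $p$. Lemma \ref{descent} gives \eqref{ap}. \qed

\section{Proofs of Theorem \ref{iff} and Corollary \ref{step2}}\label{S:iff}

\subsection{Admissibility is sufficient}
In this subsection we use the original variables. Assume (b), and reduce to $\phi=0$. It is enough to find a solution $u\in\Gamma^2(\Om)\cap C(\overline\Om)$. Indeed Theorem \ref{main}, its interior case (I) and a partition of unity then give $u\in\Gamma^\gamma(\overline\Om)$.

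By Lemmas \ref{dist} and \ref{taylor}, $f$ and the coefficients are H\"older continuous in the Euclidean sense near $\overline\Om$, with some exponent $\alpha'\in(0,1)$. Mollify them to obtain $f_\ve$ and $\Ls_\ve$. These data converge uniformly and are bounded in $\Gamma^{\alpha'}$.

At an admissible point $p$, the function $b=1-e^{-K\rho}$ satisfies $\Ls b(p)<0$ for large $K$. By compactness there are $r_0>0$ and finitely many such functions with the following property: in each ball $\{|x-x_0|\le r_0\}$, $x_0\in\pa\Om$, one of them is defined and satisfies $\Ls_\ve b\le-c$ for all small $\ve$. On $\overline\Om$ put
\[
u_{x_0}=\min\{K_0\psi,\ K_1|x-x_0|^2+K_2b\}\ \text{ in that ball},\qquad u_{x_0}=K_0\psi\ \text{ elsewhere}.
\]
Choosing $K_0,K_1,K_2$ large in this order, we get an equicontinuous family of viscosity solutions of $\Ls_\ve u_{x_0}\le-\sup|f_\ve|$. Their infimum $u^*\ge0$ is a continuous solution of the same inequality. It vanishes on $\pa\Om$ and does not depend on $\ve$.

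The comparison principle holds for $\Ls_\ve$. Indeed, the substitution $u=\psi v$ makes the zero order coefficient negative, and the principal part is $\Sigma\Sigma^T$ with $\Sigma$ smooth, so \cite[Theorem 3.3 and Example 3.6]{CIL} apply. Perron's method \cite[Theorem 4.1]{CIL} gives a continuous viscosity solution of $\Ls_\ve u_\ve=f_\ve$ with $|u_\ve|\le u^*$. It is smooth in $\Om$ by \cite{I} and \cite{H}. By case (I) with $\gamma=2+\alpha'$, the $u_\ve$ are locally bounded in $\Gamma^{2+\alpha'}$. A subsequence converges to the required solution.

\subsection{Admissibility is necessary}
We need two lemmas. The first is stated in the lifted variables.

\begin{lemma}\label{cone}
Let $\rho$ be a defining function at $p$ with $\nabla_X\rho(p)=0$, and suppose that $q=T^2_p\rho$ takes both signs.
\begin{itemize}
\item[(a)] There are a component $D'$ of $D=\{q>0\}$ and $t_n\downarrow0$ such that $D=D'\cup\delta_{-1}D'$, and each compact subset of $D'$ lies in $\Om^{p,t_n}$ for large $n$.
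\item[(b)] If $u\in\Gamma^\gamma$ vanishes on $\pa\Om$ near $p$ and $T_pu\ne0$, then the lowest homogeneous part of $T_pu$ is divisible by $q$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\Lambda\ne0$, then $D$ is an epigraph, hence connected. If $\Lambda=0$, then $q_0$ is indefinite, and $D$ is connected or has two components exchanged by $\delta_{-1}$.

Choose $\zeta$ with $q(\zeta)>0$, in $\g_2$ if $\Lambda\ne0$ and in $\g_1$ otherwise. For $x$ near $p$ and small $|\tau|$, the function $\tau\mapsto\rho(E_x(\tau\zeta))$ is increasing in the first case and convex in the second. So if $x\in\Om$ and $t>0$ is small, one of the points $E_x(\delta_{\pm t}\zeta)$ is joined to $x$ within $\{\rho>0\}$, and lies in $\Om$. Letting $x\to p$, one of the points $E_p(\delta_{\pm t}\zeta)$ lies in $\overline\Om$. It lies in $\Om$, since $\rho>0$ there. The sign is constant along some sequence $t_n\downarrow0$, and we let $D'$ be the component containing the corresponding $\delta_{\pm1}\zeta$. Now (a) follows because $t^{-2}\rho\circ E_{p,t}\to q$ locally uniformly.

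(b) Let $Q\in\Hs_l$ be the lowest part, so that $t^{-l}u\circ E_{p,t}\to Q$. Every neighbourhood of a point of $\pa D'$ meets both $D'$ and $\{q<0\}$. By (a), such a point is a limit of points of $\pa\Om^{p,t_n}$. So $Q=0$ on $\pa D'$, and by homogeneity on $\pa D$.

If $\Lambda\ne0$, then $q$ belongs to a system of polynomial coordinates and $\pa D=\{q=0\}$, so $q$ divides $Q$. If $\Lambda=0$, choose linear coordinates in which $q=z_1^2-q_1$, where $q_1$ is independent of $z_1$ and positive somewhere. Write $Q=qP+z_1Q_1+Q_0$ with $Q_0,Q_1$ independent of $z_1$. Evaluating at $z_1=\pm\sqrt{q_1}$ shows that $Q_0$ and $Q_1$ vanish on the open set $\{q_1>0\}$, hence identically.
\end{proof}

The second lemma holds in the original variables as well.

\begin{lemma}\label{power}
If $\rho\in\Gamma^\gamma(V)$ and $\e$ is given by \eqref{e}, then $\e^\beta\in\Gamma^\beta(V)$.
\end{lemma}

\begin{proof}
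On an arc of size $s\le1$ starting at $x$, $\nabla_X\rho$ varies by $O(s)$ and $\rho$ by $O(s\e(x)+s^2)$. So $\e\le C(\e(x)+s)$ on the arc, and $\e\approx\e(x)$ on it if $s\le c\e(x)$.

Give $X^J\rho$ the degree $2-|J|$. As $\e$ is bounded, $|X^J\rho|\le C\e^{2-|J|}$ for $|J|\le k$. Where $\e>0$, and for $|I|\le k-2$, the derivative $X^I\e^\beta$ is a finite sum of products $\Phi(\rho,\nabla_X\rho)\prod X^J\rho$ of total degree $\beta-|I|$. Here $|J|\le|I|+1$, and $\Phi$ is homogeneous and smooth off the origin. Hence $|X^I\e^\beta|\le C\e^{\beta-|I|}$. It follows that these derivatives exist and vanish on $\{\e=0\}$, that they are continuous, and that \eqref{holder} holds when $s\ge c\e(x)$.

Consider an $X_i$-arc with $s<c\e(x)$, and let $\vartheta=\beta-|I|\in(0,\w_i)$. We claim that each $X^J\rho$ with $|J|\le|I|+1$ varies by at most $C\e^{2-|J|}(s/\e)^\vartheta$. If $|J|+\w_i\le k$, integrate $X_iX^J\rho$. Otherwise $i=0$, $|J|=k-1$ and $\vartheta=\alpha$, and the variation is $O(s^{1+\alpha})$, which is enough. So $X^I\e^\beta$ varies by at most $C\e^\vartheta(s/\e)^\vartheta=Cs^\vartheta$.
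\end{proof}

The implication (a)$\Rightarrow$(b) is contained in the following local statement.

\begin{proposition}\label{nec}
Assume \eqref{MP} and let $p\in\pa\Om$. Suppose that for every $f\in\Gamma^\beta(\overline\Om)$ there is $u\in\Gamma^2(\Om)\cap C(\overline\Om)$, with $\Ls u=f$ in $\Om$ and $u=0$ on $\pa\Om$, which near $p$ is the restriction of a $\Gamma^\gamma$ function. Then $p$ is $\gamma$-admissible.
\end{proposition}

\begin{proof}
If $f\le0$ then $u\ge0$. Otherwise $u+\ve\psi$ would have an interior minimum equal to zero for some $\ve>0$, against \eqref{max}. Let $\rho$ be the solution for $f=-1$, extended near $p$. By \eqref{max} again, $\rho>0$ in $\Om$, so $\rho$ is a defining function.

If $\nabla_X\rho(p)\ne0$, then (N) holds. Otherwise, with $A=A(p)$, we have $L_Aq=\Ls\rho(p)=-1$, and we must show that $\lambda(p)>\gamma$. This is clear if $q\le0$. In the remaining case $q$ takes both signs, since it cannot have a minimum at $0$. We lift, and take $D'$ and $t_n$ from Lemma \ref{cone}. The right-hand sides below are functions of the original variables, multiplied by a nonnegative cutoff equal to $1$ near $p$.

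Let $u$ be the solution for some $f$, and let $Q_0,\dots,Q_k$ be the homogeneous parts of $T_pu$. By Lemma \ref{cone} and \eqref{tay}, $Q_0=Q_1=0$, and for $2\le l\le k$
\begin{equation}\label{lead}
Q_0=\dots=Q_{l-1}=0\quad\Longrightarrow\quad Q_l=qP,\ \ P\in\Hs_{l-2},\ \ SP=\lim_n t_n^{2-l}f\circ E_{p,t_n}\ \text{ in }D'.
\end{equation}

\smallskip\noindent\textbf{Step 1:} \emph{$S$ is injective on $\Ps_{k-2}$.} If not, let $j\le k-2$ be the least degree in which injectivity fails. By Lemma \ref{fischer}(a), $S$ has a nonzero kernel in $\As\cap\Hs_j$, so it does not map this space onto itself. By the same lemma, an element of $\As\cap\Hs_j$ outside $S(\As\cap\Hs_j)$ is outside $S(\Hs_j)$. Write such an element as $\Phi(q,\nabla_Yq)$, with $\Phi$ a polynomial homogeneous of degree $j$ for the weights $(2,1,\dots,1)$.

Take $f=\Phi(\rho,\nabla_X\rho)\in\Gamma^\beta$. Then $t^{-j}f\circ E_{p,t}\to\Phi(q,\nabla_Yq)$. By \eqref{lead} and the minimality of $j$, we have $Q_l=0$ for $l<j+2$. For $l=j+2$ we get $SP=\Phi(q,\nabla_Yq)$, a contradiction.

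\smallskip\noindent\textbf{Step 2:} \emph{a solution in the cone.} Take $f=-\e^\beta$, which is allowed by Lemma \ref{power}. Then $u\ge0$ in $\Om$. Since $|f|\le Cd(p,\cdot)^\beta$, Step 1 and \eqref{lead} give $T_pu=0$. So $|X^Iu|\le Cd(p,\cdot)^{\gamma-|I|}$ for $|I|\le k$. By Lemma \ref{dist}, a subsequence of $t_n^{-\gamma}u\circ E_{p,t_n}$ converges locally uniformly to a function $w$. Put $\hat\e=(q^2+|\nabla_Yq|^4)^{1/4}$. By Lemma \ref{stab}, $w$ is smooth in $D'$, and there
\[
L_Aw=-\hat\e^\beta,\qquad0\le w\le C\|z\|^\gamma,\qquad|\nabla_Yw|\le C\|z\|^{\gamma-1}.
\]

\smallskip\noindent\textbf{Step 3:} \emph{a supersolution of faster growth.} At the points of $\{\|z\|=1\}$ where $\hat\e=0$ we have $L_A(\|z\|^\beta q)=-1$. Choose $K$ so that $L_A(\|z\|^\gamma+K\|z\|^\beta q)\le-2$ at these points. By compactness and homogeneity, for $K'$ large the function $W=\|z\|^\gamma+K\|z\|^\beta q+K'w$ satisfies in $D'$
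\[
L_AW\le-\|z\|^\beta,\qquad\|z\|^\gamma\le W\le C\|z\|^\gamma,\qquad|\nabla_YW|\le C\|z\|^{\gamma-1}.
\]
Therefore, for a small $\ve>0$,
\[
L_AW^{1+\ve}=(1+\ve)W^\ve\Big(L_AW+\ve\,\frac{\langle A\nabla_YW,\nabla_YW\rangle}W\Big)<0\qquad\text{in }D'.
\]

Let $v$ be an entire null solution of growth $\mu<(1+\ve)\gamma$, and let $\tau>0$. The function $\pm v-\tau W^{1+\ve}$ is a strict subsolution in $D'$, and its upper limits at $\pa D'$ and at infinity are nonpositive. So it is nonpositive, and letting $\tau\to0$ gives $v=0$ in $D'$. The automorphism $\delta_{-1}$ preserves $L_A$ and $q$, so the same holds for $v\circ\delta_{-1}$. Hence $v=0$, and $\lambda(p)\ge(1+\ve)\gamma>\gamma$.
\end{proof}

Theorem \ref{iff} is proved.

\subsection{Smooth domains in step two}

\begin{proof}[Proof of Corollary \ref{step2}]
The stated condition makes every boundary point admissible, so it implies (a). Conversely assume (a), and let $\nabla_X\rho(p)=0$. The spanning hypothesis and $d\rho(p)\ne0$ give $\Lambda\ne0$, so $q$ takes both signs. By Theorem \ref{iff}, some defining function $\rho'$ satisfies (N) or (C) at $p$. In both cases $T_p^2\rho'\ne0$. By Lemma \ref{cone}, $T_p^2\rho'=cq$, and $c>0$ because $\rho'>0$ in $\Om$. So $\rho'$ satisfies (C), and therefore so does $\rho$.

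Now let $X_0=0$. Then $q$ descends to the Carnot group $\F/\exp(\R Y_0)$, on which $L_{A(p)}$ is a sub-Laplacian. In that group let $g$ be the Green function of $D\cap B_3$, with pole at a point $z_0\in D$ with $\|z_0\|=2$; see \cite{BLU}. Since $q$ is a barrier, $g$ extended by zero is a bounded null solution in $B_1$. It is positive on the curve $\delta_\theta z_0$, $0<\theta<1$, and the scale-invariant Harnack inequality gives $g(\delta_\theta z_0)\ge c\theta^M$ for some $M$. If $\lambda(p)=\infty$, this contradicts Lemma \ref{model}, applied to the pull-back of $g$ with $k>M$.
\end{proof}

\begin{example}\label{ball}
Let $\Ls$ be the sub-Laplacian of $\mathbb H^2=\R^4_x\times\R_t$, with $X_j=\pa_{x_j}-\frac12x_{j+2}\pa_t$ and $X_{j+2}=\pa_{x_{j+2}}+\frac12x_j\pa_t$ for $j=1,2$. Let $\Om=\{|x|^2+t^2<R^2\}$. Its characteristic points are $(0,\mp R)$. There $q=\pm2Rt-|x|^2$ and $\Ls q=-8$. The cone is one of the paraboloids studied in \cite{Je2}.

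On functions of $s=|x|^2/4$ and $t$ we have $\Ls=s(\pa_s^2+\frac2s\pa_s+\pa_t^2)$, which is $s$ times the axially symmetric Laplacian of $\R^4$. The set $\{q>0\}$ becomes the circular cone of half-angle $\vartheta_0=\arctan(R/2)$. If $\vartheta$ is the angle from its axis and $a=\pi/\vartheta_0$, then
\[
(s^2+t^2)^{(a-1)/2}\,\frac{\sin a\vartheta}{\sin\vartheta}
\]
is a positive null solution, homogeneous of degree $2a-2$ on $\mathbb H^2$. By Lemma \ref{liou}(c),(d) and Corollary \ref{step2}, the Dirichlet problem in $\Om$ is solvable in $\Gamma^{k+\alpha}(\overline\Om)$ for all data if and only if
\[
k+\alpha<\frac{2\pi}{\arctan(R/2)}-2 .
\]
\end{example}

\begin{thebibliography}{BGM2}

\bibitem[AT]{AT} F. Abedin \& G. Tralli, \emph{Boundary regularity for subelliptic equations in the Heisenberg group}, arXiv:2506.05151.

\bibitem[BCC]{BCC} A. Baldi, G. Citti \& G. Cupini, \emph{Schauder estimates at the boundary for sub-Laplacians in Carnot groups}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

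\bibitem[BGM1]{BGM1} A. Banerjee, N. Garofalo \& I. H. Munive, \emph{Compactness methods for $\Gamma^{1,\alpha}$ boundary Schauder estimates in Carnot groups}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

\bibitem[BGM2]{BGM2} A. Banerjee, N. Garofalo \& I. H. Munive, \emph{Higher order boundary Schauder estimates in Carnot groups}, Math. Ann. (2024); arXiv:2210.12950.

\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli \& F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, Berlin, 2007.

\bibitem[BB1]{BB1} M. Bramanti \& L. Brandolini, \emph{A proof of H\"ormander's theorem for sublaplacians on Carnot groups}, Nonlinear Anal. \textbf{126} (2015).

\bibitem[BB2]{BB2} M. Bramanti \& L. Brandolini, \emph{H\"ormander operators}, World Scientific, 2023.

\bibitem[BZ]{BZ} M. Bramanti \& M. Zhu, \emph{$L^p$ and Schauder estimates for nonvariational operators structured on H\"ormander vector fields with drift}, Anal. PDE \textbf{6} (2013), 1793--1855.

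\bibitem[BC]{BC} M. Brelot \& G. Choquet, \emph{Polyn\^omes harmoniques et polyharmoniques}, Second colloque sur les \'equations aux d\'eriv\'ees partielles (Bruxelles, 1954), 45--66.

\bibitem[Ca]{Ca} L. Caffarelli, \emph{Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. (2) \textbf{130} (1989), 189--213.

\bibitem[CH]{CH} L. Capogna \& Q. Han, \emph{Pointwise Schauder estimates for second order linear equations in Carnot groups}, Harmonic analysis at Mount Holyoke, Contemp. Math., Amer. Math. Soc., 2003, 45--69.

\bibitem[CGS]{CGS} G. Citti, G. Giovannardi \& Y. Sire, \emph{Schauder estimates up to the boundary on H-type groups: an approach via the double layer potential}, arXiv:2104.08115.

\bibitem[CIL]{CIL} M. G. Crandall, H. Ishii \& P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

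\bibitem[De]{De} M. Derridj, \emph{Un probl\`eme aux limites pour une classe d'op\'erateurs du second ordre hypoelliptiques}, Ann. Inst. Fourier \textbf{21} (1971), no. 4, 99--148.

\bibitem[DS]{DS} D. De Silva \& O. Savin, \emph{A note on higher regularity boundary Harnack inequality}, Discrete Contin. Dyn. Syst. \textbf{35} (2015), 6155--6163.

\bibitem[FS]{FS} G. B. Folland \& E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem[H]{H} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem[I]{I} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995), 101--120.

\bibitem[Je1]{Je1} D. Jerison, \emph{The Dirichlet problem for the Kohn Laplacian on the Heisenberg group. I}, J. Funct. Anal. \textbf{43} (1981), 97--142.

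\bibitem[Je2]{Je2} D. Jerison, \emph{The Dirichlet problem for the Kohn Laplacian on the Heisenberg group. II}, J. Funct. Anal. \textbf{43} (1981), 224--257.

\bibitem[KS]{KS} D. Khavinson \& H. S. Shapiro, \emph{Dirichlet's problem when the data is an entire function}, Bull. London Math. Soc. \textbf{24} (1992), 456--468.

\bibitem[KN]{KN} J. J. Kohn \& L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem[Ko]{Ko} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. \textbf{16} (1967), 209--292.

\bibitem[NSW]{NSW} A. Nagel, E. M. Stein \& S. Wainger, \emph{Balls and metrics defined by vector fields. I. Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem[RoS]{RoS} X. Ros-Oton \& J. Serra, \emph{Regularity theory for general stable operators}, J. Differential Equations \textbf{260} (2016), 8675--8715.

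\bibitem[RS]{RS} L. P. Rothschild \& E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. \textbf{137} (1976), 247--320.

\bibitem[Si]{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem[St1]{St1} B. Street, \emph{Function spaces and trace theorems for maximally subelliptic boundary value problems}, arXiv:2510.12775.

\bibitem[St2]{St2} B. Street, \emph{A priori estimates for maximally subelliptic quadratic forms}, arXiv:2602.02441.

\bibitem[St3]{St3} B. Street, \emph{Higher-order Gaussian bounds for maximally subelliptic boundary value problems}, arXiv:2609.00245.

\bibitem[W]{W} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\end{thebibliography}
\end{document}
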